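\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,url}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MF}{\mathrm{MF}}

\title{The phases of the \(\mathbb{Z}_2\) lattice Higgs model\\ up to the Ising critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

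\begin{abstract}
Wegner, and later Fradkin and Shenker, predicted that the free phase of the \(\Z_2\) lattice Higgs model is bounded by a line of phase transitions which ends at the critical point \(\kappa_c\) of the Ising model and at the critical point \(\beta_c\) of the pure gauge theory. In this paper, we show that in three dimensions the model is topologically ordered for all \(\beta>\beta_c\) and \(\kappa<\kappa_c\), and that a connected set of transition points joins the two critical points. We also prove a mass gap, a pure perimeter law for Wilson lines, and positivity of the Marcu--Fredenhagen ratio for every \(\kappa>\kappa_c\) when \(\beta\) is large, in any dimension \(m\geq3\), and for every \(\beta<\beta_c\) when \(\kappa\) is small and \(m=3\).
\end{abstract}

\section{Introduction}

The \(\Z_2\) lattice Higgs model, introduced by Wegner~\cite{We}, is the simplest model of a gauge field coupled to matter. In three dimensions, it is also the Euclidean counterpart of the toric code in a magnetic field~\cite{TKPS}. It has no local order parameter, and the basic problem is to say where its phases lie and what tells them apart. The predicted answer is the phase diagram of Fradkin and Shenker~\cite{FS}. Rigorous work on it has mostly relied on expansions, which converge only far from the predicted transitions. In this paper, we obtain results which reach the critical points.

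Let \(m\geq 3\), and let \(\rho(0)=1\) and \(\rho(1)=-1\). On a box in \(\Z^m\) or on a discrete torus, the model gives a \(\Z_2\)-valued 1-form \(\sigma\) a probability proportional to
\[
\exp\Bigl(\beta\sum_p\rho\bigl(d\sigma(p)\bigr)+\kappa\sum_e\rho\bigl(\sigma(e)\bigr)\Bigr),
\]
where, as in~\cite{Fo25}, the sums are over oriented plaquettes and edges. We use the parameters
\[
t\coloneqq\tanh 2\kappa,\qquad u\coloneqq e^{-4\beta},\qquad v\coloneqq e^{-4\kappa}=\frac{1-t}{1+t},
\]
and let \((t,u)\) range over \([0,1]^2\). Open sets and boundaries are taken relative to this square. If \(|\cdot|\) counts the unoriented cells in the support of a form, then the model on the torus \(\T_N=(\Z/N\Z)^m\) is
\[
\mu_N(\sigma)=Z_N^{-1}u^{|d\sigma|}v^{|\sigma|}.
\]
We write \(\E_N\) for its expectation, and \(\langle\cdot\rangle_{\beta,\kappa}\) for the infinite volume limit with free boundary conditions. For a set of edges \(\gamma\), we let \(W_\gamma\coloneqq\prod_{e\in\gamma}\rho(\sigma(e))\).

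When \(\beta=\infty\), the model reduces to the Ising model. We denote its critical point by \(\kappa_c\), and put \(t_c\coloneqq\tanh2\kappa_c\). When \(\kappa=0\), we obtain the pure gauge theory. For \(m=3\), it is dual to the Ising model, and its critical point is given by \(e^{-4\beta_c}=t_c\).

The phases are expected to differ in their number of ground states on a torus, which should be one in the \emph{Higgs/confinement phase} and \(2^{m-1}\) in the \emph{free phase}. To make this precise, let \(\lambda_1\geq\lambda_2\geq\dots\geq0\) be the eigenvalues of the transfer matrix of \(\T_N\) (see Section~\ref{sec: transfer}), and let
\[
f\coloneqq\lim_{N\to\infty}N^{-m}\log Z_N,\qquad D_N\coloneqq Z_Ne^{-fN^m}.
\]
Our first result concerns the rectangle
\[
\cR\coloneqq[0,t_c)\times[0,u_m),\qquad\text{where } u_3\coloneqq t_c \text{ and } u_m\coloneqq\frac1{20(m-2)}\text{ for }m\geq4.
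\]
For \(m=3\), this is the whole region \(\{\beta>\beta_c,\ \kappa<\kappa_c\}\).

\begin{theorem}\label{thm: free}
Let \((t,u)\in\cR\). Then there are \(C,c>0\), uniform on compact subsets of \(\cR\), such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item We have \(\lambda_{2^{m-1}}\geq(1-Ce^{-cN})\lambda_1\), and \(\liminf_{N\to\infty} D_N\geq2^{m-1}\).
\item Let \(h(\sigma)\in\Z_2^m\) be the holonomy of \(\sigma\) around the torus after removal of its small vortices, defined in~\eqref{eq: h}, and let \(B\) be a box of side at most \(N/2\). Up to an error \(Ce^{-cN}\) in total variation, \(h(\sigma)\) is uniformly distributed and independent of \(\sigma|_B\).
\end{enumerate}
\end{theorem}

The ground state is thus degenerate, and the sectors responsible for this cannot be distinguished locally. This is what we mean by \emph{topological order}. Simulations for \(m=3\) place the corner of the free phase at \((2\beta,2\kappa)\approx(0.7525,0.2258)\) (see~\cite{BV}), while the corner of \(\cR\) is at about \((0.7614,0.2217)\). Hence \(\cR\) should be almost all of the free phase.

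Our second result shows that \(t_c\) cannot be increased in Theorem~\ref{thm: free}, and that there is a bulk phase transition. To state it, let
\[
\cH\coloneqq\{(t,u)\colon D_N\to1\},\qquad \cF\coloneqq\{(t,u)\in\cR\colon D_N\to2^{m-1}\}.
\]
Let \(\Gamma_\cF\coloneqq\cR\cap\{tu=0\}\). Let \(\Gamma_\cH\) be the union of \(\{t=1\}\), \(\{u=1\}\), \((t_c,1]\times\{0\}\) and, if \(m=3\), also \(\{0\}\times(t_c,1]\). For \(m=3\), these two arcs cover all four sides of the square except for the two critical points. Finally, with \(e\) an edge and \(p\) a plaquette, let
\[
\Delta_N\coloneqq\sup_{M\geq N}\ \max_{\gamma\in\{e,\partial p\}}\bigl|\E_N[W_\gamma]-\E_M[W_\gamma]\bigr|.
\]

\begin{theorem}\label{thm: diagram}
Let \(m\geq3\). Put \(q=1\) on \(\cH\) and \(q=2^{m-1}\) on \(\cF\).
\begin{enumerate}[label=(\roman*)]
\item The sets \(\cH\) and \(\cF\) are open. Locally uniformly on them, there is \(c>0\) such that for all large \(N\),
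\[
\lambda_{q+1}\leq e^{-c}\lambda_1,\qquad |D_N-q|\leq e^{-cN},\qquad \Delta_N\leq e^{-cN}.
\]
\item We have \(\Gamma_\cH\subseteq\cH\) and \(\Gamma_\cF\subseteq\cF\).
\item Every point of \(\partial\cH\) is a transition point, in the sense that each of its neighborhoods \(U\) satisfies \(\liminf_{N\to\infty}N^m\sup_U\Delta_N>0\).
\item There is a compact connected set \(\Sigma\subseteq\partial\cH\) which separates \(\cR\) from \(\Gamma_\cH\) and meets the side \(\beta=\infty\) exactly at \(\kappa_c\). If \(m=3\), it meets the side \(\kappa=0\) exactly at \(\beta_c\).
\end{enumerate}
\end{theorem}

By~\eqref{eq: sandwich} below, \(\Delta_N\) is at most the influence of the boundary conditions of a box of side \(N/2\) on a local observable at its center. Part (iii) therefore says that exponential mixing breaks down at \(\partial\cH\).

Our last result concerns Wilson lines. Let \(\gamma_n\) be a straight path of length \(n\). Cut the boundary of a square of side \(2n\) at the midpoints of two opposite sides, and call the two halves \(\gamma_n'\) and \(\gamma_n''\). The \emph{Marcu--Fredenhagen ratio} is
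\[
\MF_n\coloneqq\frac{\langle W_{\gamma_n'}\rangle_{\beta,\kappa}\langle W_{\gamma_n''}\rangle_{\beta,\kappa}}{\langle W_{\gamma_n'+\gamma_n''}\rangle_{\beta,\kappa}}.
\]
In the Higgs/confinement phase, \(\langle W_{\gamma_n}\rangle_{\beta,\kappa}\) is predicted to have a pure perimeter law~\cite{BF}, and \(\MF_n\) to stay positive~\cite{FM}.

\begin{theorem}\label{thm: lines}
There are open sets \(\cH'\) and \(\cF'\), with \(\Gamma_\cH\subseteq\cH'\subseteq\cH\) and \(\Gamma_\cF\subseteq\cF'\subseteq\cF\), such that the following hold for \(\beta,\kappa\in(0,\infty)\).
\begin{enumerate}[label=(\roman*)]
\item If \((t,u)\in\cH'\), then \(\liminf_{n\to\infty}\MF_n>0\), and there are \(a,\alpha,c>0\) such that
\[
\langle W_{\gamma_n}\rangle_{\beta,\kappa}=ae^{-\alpha n}\bigl(1+O(e^{-cn})\bigr).
\]
\item If \((t,u)\in\cF'\), then \(\MF_n\to0\).
\end{enumerate}
\end{theorem}

In particular, if \(\kappa\neq\kappa_c\) and \(\beta\geq\beta_0(\kappa)\), then \(\MF_n\to0\) if and only if \(\kappa<\kappa_c\). If \(m=3\), \(\beta\neq\beta_c\) and \(0<\kappa\leq\kappa_0(\beta)\), then \(\MF_n\to0\) if and only if \(\beta>\beta_c\).

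The proofs use no cluster expansion. For Theorem~\ref{thm: free}, we represent the model by a random set of edges and a random set of plaquettes, and dominate each of them by a subcritical percolation model. The holonomy then splits the transfer matrix into \(2^{m-1}\) nearly orthogonal parts of nearly equal norm. For Theorem~\ref{thm: diagram}, we use that the transfer matrices in all directions are positive semidefinite to show that if \(D_N\) is close to \(q\) at one scale, then it converges to \(q\). This is an open condition, which we verify at \(\beta=\infty\) from known results on the Ising model. For Theorem~\ref{thm: lines}, we carry out a similar induction on scales for the transfer matrix with a Wilson line inserted.

Three questions are not settled here. We do not prove that \(\cF=\cR\), that \(\cH'\) can be taken to be all of \(\cH\), or that there is no intermediate phase between \(\cF\) and \(\cH\).

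\subsection{Related papers}

The model was analyzed by convergent expansions for small \(\beta\) or large \(\kappa\) in~\cite{OS,FS}, and for large \(\beta\) and small \(\kappa\) in~\cite{MM,FM}. In these regimes, Forsstr\"om determined the behavior of the Marcu--Fredenhagen ratio~\cite{Fo24a}, and in the first of them she proved the pure perimeter law~\cite{Fo24b}. The starting point of the present paper is her comparison~\cite{Fo25} of Wilson lines with Ising correlations, in which \(\kappa\) is small and \(\beta\) grows with the length of the line. Here, all parameters are kept fixed, and \(\kappa\) may be arbitrarily close to \(\kappa_c\).

Eldridge, Forsstr\"om and Schweinhart~\cite{EFS} introduced the cellular representation that we use, and compared it with Bernoulli percolation. They state the conjectured diagram for \(\MF_n\), and establish it for small \(\beta\), for large \(\kappa\), and for large \(\beta\) and small \(\kappa\). Theorem~\ref{thm: lines}(i) extends the first two of these regions to the critical points. Theorem~\ref{thm: lines}(ii) is a simple comparison with the two limiting models, which we include for completeness.

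For the toric code, the degeneracy and the gap are stable under sufficiently small perturbations~\cite{BHM}. We are not aware of an earlier proof of degeneracy up to the critical couplings. The idea of patching small vortices to define an order parameter comes from the physics literature, see~\cite{HL,SSN}.

The doubling argument in Section~\ref{sec: criterion} is a version of the purity bootstrap from the proof of the Haldane gap~\cite{OA}. Extensions of it to higher dimensions and to near degeneracy were given by Grover~\cite{Gro}, and its stability under changes of the parameters was used by Tasaki~\cite{Ta}. We claim no novelty for this mechanism, but we give a full proof of the form we need.

\subsection{Structure of paper}

Section~\ref{sec: background} collects notation and known results. Theorem~\ref{thm: free} is proven in Section~\ref{sec: free}. Section~\ref{sec: criterion} contains the finite-size criterion, which we use in Section~\ref{sec: diagram} to prove Theorem~\ref{thm: diagram}. Finally, Theorem~\ref{thm: lines} is proven in Section~\ref{sec: lines}.

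\section{Background}\label{sec: background}

In this section, we fix notation, describe the transfer matrices and the cellular representation, and state the results that we quote.

\subsection{Notation}

For \(\bL=(L_1,\dots,L_m)\), we let \(\T_\bL\) be the torus with these side lengths, and let \(|\bL|\coloneqq\prod_i L_i\). We define \(Z_\bL\), \(\mu_\bL\) and \(\E_\bL\) as before, and let \(D_\bL\coloneqq Z_\bL e^{-f|\bL|}\). The vector obtained from \(\bL\) by doubling \(L_i\) is denoted by \(2_i\bL\). We write \(B_k\coloneqq[-k,k]^m\), use \(\ell^\infty\)-distances, and identify sets of edges with \(\Z_2\)-valued chains.

Side lengths are always assumed to be sufficiently large. The constants \(C,c>0\) may change from line to line. Unless we say otherwise, they depend only on \(m\) and on the compact set of parameters under consideration.

\subsubsection{Vortices and holonomy}

Two plaquettes are adjacent if they lie in a common 3-cell. The restrictions of \(d\sigma\) to the connected components of its support are closed 2-forms, called the \emph{vortices} of \(\sigma\). Given \(L\leq\min_i L_i\), we call a set of cells \emph{small} if it lies in a box of side \(L/10\). On \(\T_N\), we take \(L=N\).

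Let \(\nu\) be a small vortex, and enlarge the smallest box containing it by one step in each direction. Since \(m\geq3\), the second cohomology of a box relative to its boundary vanishes. Hence \(\nu=d\tau_\nu\) for a 1-form \(\tau_\nu\) supported in the enlarged box. Fix a vertex, let \(P_i\) be the straight loop through it in direction \(i\), and define
\begin{equation}\label{eq: h}
h_i(\sigma)\coloneqq\sigma(P_i)+\sum_{\nu\text{ small vortex of }\sigma}\tau_\nu(P_i),\qquad i=1,\dots,m.
\end{equation}
A closed 1-form takes the same value on all translates of \(P_i\). Two choices of \(\tau_\nu\) differ by a closed form whose support misses some translate, so \(h\) does not depend on these choices. If all vortices of \(\sigma\) are small, then \(\sigma+\sum_\nu\tau_\nu\) is closed, so \(h(\sigma)\) does not depend on the chosen vertex either.

\subsection{Transfer matrices}\label{sec: transfer}

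Fix a direction \(i\). We consider matrices indexed by the 1-forms \(\zeta\) on the slice \(\{x_i=0\}\) of \(\T_\bL\). Let \(X_e\) be the permutation matrix which flips \(\zeta(e)\), let \(G_x\coloneqq\prod_{e\ni x}X_e\), and let \(V\) be diagonal with entries \((u^{|d\zeta|}v^{|\zeta|})^{1/2}\). The transfer matrix is
\begin{equation}\label{eq: T}
T\coloneqq V\prod_e(I+uX_e)\prod_x(I+vG_x)\,V,
\end{equation}
where the products are over the edges and vertices of the slice. Its entries are
\[
T(\zeta,\zeta')=V(\zeta)V(\zeta')\sum_gv^{|g|}u^{|\zeta+\zeta'+dg|},
\]
where \(g\) ranges over the values of \(\sigma\) on the edges between two consecutive slices. Hence \(Z_\bL=\tr T^{L_i}\). The matrices \(X_e\) and \(G_x\) are commuting symmetric involutions, so \(T\) is positive semidefinite. Inserting a Wilson line in direction \(i\) through \(x\) replaces \(I+vG_x\) by \(I-vG_x\), and the resulting matrix is again positive semidefinite.

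We write \(\hat\lambda_j\coloneqq\lambda_j/\lambda_1\) and \(\hat T\coloneqq T/\lambda_1\). Since \(\lambda_1\geq T(0,0)\geq1\), these are continuous in \((t,u)\). They depend on \(i\) and on the slice, but not on \(L_i\).

As \(Z_\bL=\sum_j\lambda_j^{L_i}\), the function \(\log Z_\bL\) is convex in each \(L_i\), and \(|\bL|^{-1}\log Z_\bL\) is non-increasing in each \(L_i\). In particular, \(f\) exists and equals \(\inf_\bL|\bL|^{-1}\log Z_\bL\). Sending the \(i\)th side to infinity shows that \(\lambda_1^{L_i}\geq e^{f|\bL|}\), and hence
\begin{equation}\label{eq: D lower}
D_\bL\geq\sum_j\hat\lambda_j^{L_i}.
\end{equation}

\subsection{The cellular representation}

Following~\cite{EFS}, for a set of edges \(A\) and a set of plaquettes \(Q\), let
\[
K(A,Q)\coloneqq\{\sigma\colon\sigma|_A=0,\ \supp d\sigma\subseteq Q\}.
\]
Give the triple \((\sigma,A,Q)\) the weight
\[
(1-v)^{|A|}v^{|A^c|}\,u^{|Q|}(1-u)^{|Q^c|}\,\mathbf 1\bigl(\sigma\in K(A,Q)\bigr).
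\]
Summing over \(A\) and \(Q\) gives \(v^{|\sigma|}u^{|d\sigma|}\), so \(\sigma\) has law \(\mu_\bL\). Given \((A,Q)\), the form \(\sigma\) is uniform on the group \(K(A,Q)\). In particular, the conditional expectation of \(W_\gamma\) is one if \(\sigma(\gamma)=0\) for all \(\sigma\in K(A,Q)\), and zero otherwise. Our \(Q\) is the complement of the set of open plaquettes in~\cite{EFS}.

\subsection{Correlation inequalities and duality}

The variables \(\rho(\sigma(e))\) form a ferromagnet. By the Griffiths inequalities~\cite{Gi}, \(\E[W_\gamma]\) is increasing in every coupling constant, and
\begin{equation}\label{eq: griffiths}
\E[W_{\gamma+\gamma'}]\geq\E[W_\gamma]\,\E[W_{\gamma'}],\qquad\E[W_\gamma]\geq t^{|\gamma|}.
\end{equation}
For a box \(B\) in the torus, let \(\E_B^0\) refer to free boundary conditions, and \(\E_B^+\) to the condition \(\sigma=0\) outside \(B\). For \(\gamma\) in \(B\), monotonicity gives
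\begin{equation}\label{eq: sandwich}
\E^0_B[W_\gamma]\leq\E_\bL[W_\gamma]\leq\E^+_B[W_\gamma].
\end{equation}
The next lemma, due to Lebowitz~\cite{Le}, lets us pass from tori to free boundary conditions.

\begin{lemma}\label{lem: lebowitz}
If \(\beta,\kappa\in(0,\infty)\) and \(f\) is differentiable in \(\kappa\) at \((\beta,\kappa)\), then \(\E_N[W_\gamma]\to\langle W_\gamma\rangle_{\beta,\kappa}\) for every finite \(\gamma\).
\end{lemma}

\begin{proof}
Let \(\langle\cdot\rangle\) and \(\langle\cdot\rangle^+\) be the monotone limits of \(\E^0_B\) and \(\E^+_B\). By convexity and differentiability of the free energy, \(\langle W_e\rangle^+=\langle W_e\rangle\) for every edge \(e\). The inequality of~\cite{Le} states that
\[
\bigl|\langle W_\gamma\rangle^+\langle W_{\gamma+e}\rangle-\langle W_\gamma\rangle\langle W_{\gamma+e}\rangle^+\bigr|\leq\langle W_e\rangle^+-\langle W_e\rangle.
\]
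All these expectations are positive, so \(\langle W_\gamma\rangle^+=\langle W_\gamma\rangle\) by induction on \(|\gamma|\). The claim now follows from~\eqref{eq: sandwich}.
\end{proof}

When \(m=3\), the model is self-dual~\cite{We}. Indeed, let \(u^*=(1-u)/(1+u)\). For \(x\in\{0,1\}\), we have \(v^x=\frac{1+v}2(1+t\rho(x))\) and \(u^x=\frac{1+u}2(1+u^*\rho(x))\). Expanding and summing over \(\sigma\) gives
\[
Z_\bL=\Bigl(\frac{(1+u)(1+v)}2\Bigr)^{3|\bL|}\sum_\omega(u^*)^{|\omega|}t^{|\partial\omega|},
\]
where \(\omega\) ranges over all sets of plaquettes. These are the 1-forms on the dual torus, with \(\partial\) acting as \(d\). Hence
\begin{equation}\label{eq: duality}
D_\bL(t,u)=D_\bL(u,t)\qquad\text{if }m=3.
\end{equation}

\subsection{The FK--Ising model}

Let \(\phi_t\) be the random-cluster measure with cluster weight \(2\) and edge parameter \(2t/(1+t)\). Given all other edges, an edge is open with probability \(2t/(1+t)\) if its endpoints are connected, and with probability \(t\) otherwise. We use the FKG inequality, Holley's criterion, comparison of boundary conditions and the Edwards--Sokal coupling as presented in~\cite{Gri}. The superscripts \(0\) and \(1\) denote free and wired boundary conditions.

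If \(t<t_c\), then by~\cite{DRT} there is \(c>0\) such that
\begin{equation}\label{eq: subcritical}
\phi^1_{B_k,t}(0\leftrightarrow\partial B_k)\leq e^{-ck}.
\end{equation}
By monotonicity, this is uniform on compact subsets of \([0,t_c)\).

Now fix \(t\in(t_c,1)\). Then the Ising two-point function with free boundary conditions is bounded away from zero. Call a translate of \(B_k\) \emph{good} if it contains an open cluster which touches all its faces and contains every open path in the box of diameter at least \(k\). By~\cite{Pi,Bo} (see~\cite[Section~3.1]{DGR}), for all boundary conditions \(\xi\),
\begin{equation}\label{eq: good}
\phi^\xi_{B_{2k},t}(B_k\text{ is good})\geq1-e^{-ck}.
\end{equation}
By~\cite[Proposition~1.5]{DGR}, for an edge \(e\) at the origin,
\begin{equation}\label{eq: mixing}
\phi^1_{B_k,t}(e\text{ is open})-\phi^0_{B_k,t}(e\text{ is open})\leq\exp\bigl(-c(\log k)^{1+c}\bigr).
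\end{equation}
We need no uniformity in \(t\) in the last two estimates.

\section{Proof of Theorem~\ref{thm: free}}\label{sec: free}

In this section, \((t,u)\) lies in a fixed compact subset of \(\cR\), and all sides of the torus are at least \(L\). The first lemma shows that \(A\) and \(Q\) are both subcritical, regardless of how they interact.

\begin{lemma}\label{lem: domination}
The set \(A\) is stochastically dominated by \(\phi_t\) on the torus. The set \(Q\) is dominated by Bernoulli percolation with parameter \(2u/(1+u)\) and, if \(m=3\), by \(\phi_u\) on the dual torus. Consequently, for \(k\leq L/10\), the component of a given edge in \(A\), or of a given plaquette in \(Q\), fails to lie in a box of side \(k\) with probability at most \(Ce^{-ck}\).
\end{lemma}

\begin{proof}
The group \(K(A\cup e,Q)\) has index one or two in \(K(A\setminus e,Q)\). Given \(Q\) and \(A\setminus e\), the probability that \(e\in A\) is \(1-v=2t/(1+t)\) in the first case and \(t\) in the second. Suppose that the endpoints of \(e\) are not connected in \(A\setminus e\), and let \(g\) be the indicator of the cluster of one of them. Then \(dg\in K(A\setminus e,Q)\) and \(dg(e)=1\), so the index is two. The first claim follows from Holley's criterion.

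In the same way, given \(A\) and \(Q\setminus p\), the probability that \(p\in Q\) is \(2u/(1+u)\) if some \(\sigma\in K(A,Q\cup p)\) has \(d\sigma(p)=1\), and \(u\) otherwise. This gives the Bernoulli domination. If \(m=3\), the edges dual to \(\supp d\sigma\) form a graph with even degrees. Such a \(\sigma\) can then exist only if the endpoints of the edge dual to \(p\) are connected by edges dual to \(Q\setminus p\). Hence \(Q\) is dominated by \(\phi_u\).

For \(A\), and for \(Q\) when \(m=3\), the last claim follows from~\eqref{eq: subcritical}. For \(Q\) when \(m\geq4\), it follows by counting paths, since a plaquette has \(10(m-2)\) neighbors and \(20(m-2)u<1\).
\end{proof}

Let \(\mathcal G\) be the event that all components of \(A\) and of \(Q\) are small. By Lemma~\ref{lem: domination}, there is \(c_0>0\) such that
\begin{equation}\label{eq: G}
\mathbb P(\mathcal G^c)\leq C|\bL|e^{-c_0L}.
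\end{equation}
The next lemma gives the law of the holonomy on this event.

\begin{lemma}\label{lem: uniform}
Let \(B\) be a box of side at most \(L/2\). Given \((A,Q)\in\mathcal G\), all vortices of \(\sigma\) are small, and \(h(\sigma)\) is uniform on \(\Z_2^m\) and independent of \(\sigma|_B\).
\end{lemma}

\begin{proof}
Every vortex lies in a component of \(Q\), and is therefore small. For each \(i\), let \(\chi_i\) be the indicator of the edges which cross a hyperplane perpendicular to direction \(i\), chosen at distance at least \(L/5\) from \(B\). For \(a\in\Z_2^m\), the form \(\chi\coloneqq\sum_i a_i\chi_i\) is closed, and \(\chi(P_i)=a_i\).

Each cluster of \(A\) lies in a box, on which \(\chi\) is exact. We can thus define a 0-form \(g\), one cluster at a time, such that \(dg=\chi\) on \(A\), and such that \(g=0\) on the clusters on whose edges \(\chi\) vanishes. Then \(\chi+dg\) is a closed element of \(K(A,Q)\) which vanishes on \(B\). Adding it to \(\sigma\) preserves the conditional law of \(\sigma\), changes neither \(\sigma|_B\) nor the vortices, and adds \(a\) to \(h(\sigma)\).
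\end{proof}

We now turn this into a statement about the spectrum. For later use, we allow slices which are not cubes.

\begin{proposition}\label{prop: degeneracy}
Let \(q=2^{m-1}\). If all sides of the slice are in \([L,4L]\), then \(\hat\lambda_q\geq1-Ce^{-cL}\).
\end{proposition}

\begin{proof}
We may assume that the transfer direction is \(m\). An entry of \(\hat T^{2L}\) is a sum of weights of configurations in a slab of width \(2L\). Define \(h'=(h_1,\dots,h_{m-1})\) using a vertex in the middle slice of this slab. Only small vortices near that slice contribute to \(h'\). Hence \(h'\) is a function of the configuration in the slab, and it is invariant under reflection in the middle slice. For \(a\in\Z_2^{m-1}\), let \(T_a\) be the part of \(\hat T^{2L}\) which comes from configurations with \(h'=a\). The matrices \(T_a\) are symmetric, have non-negative entries, and sum to \(\hat T^{2L}\).

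Let \(k\coloneqq\lfloor e^{c_0L/2}\rfloor\), and consider the torus formed by \(k\) slabs. By~\eqref{eq: G}, \(\mathcal G\) has probability at least \(1/2\). On \(\mathcal G\), all slabs have the same value of \(h'\), and this value is uniform by Lemma~\ref{lem: uniform}. Therefore
\[
\tr T_a^k\geq\frac1{2q}\tr\hat T^{2Lk}\geq\frac1{2q}.
\]
The matrices have dimension at most \(2^{CL^{m-1}}\). It follows that \(\|T_a\|\geq1-\eta\), where \(\eta\coloneqq CL^{m-1}/k\).

By the Perron--Frobenius theorem, there are unit vectors \(\psi_a\) with non-negative entries such that \(T_a\psi_a=\|T_a\|\psi_a\). Since all entries are non-negative, for \(b\neq a\) we have
\[
1\geq\|\hat T^{2L}\psi_a\|^2\geq\|T_a\psi_a\|^2+\|T_b\psi_a\|^2.
\]
Thus \(\|T_b\|\langle\psi_a,\psi_b\rangle=\langle T_b\psi_a,\psi_b\rangle\leq\sqrt{2\eta}\). Moreover, \(\langle\psi_a,(I-\hat T^{2L})\psi_a\rangle\leq\eta\). Let \(\psi=\sum_ar_a\psi_a\). As \(I-\hat T^{2L}\) is positive semidefinite, we obtain
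\[
\|\psi\|^2\geq\frac12\sum_ar_a^2,\qquad\langle\psi,(I-\hat T^{2L})\psi\rangle\leq\eta\Bigl(\sum_a|r_a|\Bigr)^2\leq2q\eta\|\psi\|^2.
\]
The min-max principle now gives \(\hat\lambda_q\geq\hat\lambda_q^{2L}\geq1-2q\eta\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: free}]
Part (i) follows from Proposition~\ref{prop: degeneracy} and~\eqref{eq: D lower}. Part (ii) follows from Lemma~\ref{lem: uniform} and~\eqref{eq: G}.
\end{proof}

\section{A finite-size criterion}\label{sec: criterion}

In this section, we show that membership of \(\cH\) or \(\cF\) can be checked at a single scale, by the doubling argument of~\cite{OA,Gro}. We treat two cases together. Either \(q=1\) and \((t,u)\) is arbitrary, or \(q=2^{m-1}\) and \((t,u)\) lies in a fixed compact subset of \(\cR\).

Using the eigenvalues for direction \(i\), define
\[
x_i(\bL)\coloneqq\sum_{j>q}\hat\lambda_j^{L_i},\qquad s_\bL\coloneqq\log\frac{D_\bL}q,\qquad\pi_i(\bL)\coloneqq\log\frac{Z_\bL^2}{qZ_{2_i\bL}}=2s_\bL-s_{2_i\bL}.
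\]
Let \(\bL\in[L,4L]^m\), and let \(y=\sum_{j\leq q}\hat\lambda_j^{L_i}\) and \(y'=\sum_{j\leq q}\hat\lambda_j^{2L_i}\). Both lie in \([q-Ce^{-cL},q]\). This is trivial if \(q=1\), and follows from Proposition~\ref{prop: degeneracy} otherwise. We have \(e^{\pi_i}=(y+x_i)^2/(q(y'+x'))\) for some \(x'\in[0,x_i]\), and \(y'\leq y\). Together with~\eqref{eq: D lower}, this shows that for a fixed sequence \(\eta_L=Ce^{-cL}\),
\begin{equation}\label{eq: pi x}
\log\bigl(1+x_i(\bL)/q\bigr)-\eta_L\leq\pi_i(\bL)\leq2x_i(\bL)+\eta_L,
\end{equation}
\begin{equation}\label{eq: D x}
D_\bL\geq q+x_i(\bL)-\eta_L.
\end{equation}
Let \(X(L)\) be the maximum of \(x_i(\bL)\) over all \(i\) and all \(\bL\in\{L,2L\}^m\). The following lemma shows that doubling the scale essentially squares \(X\).

\begin{lemma}\label{lem: doubling}
There is \(C_*\geq1\), depending only on \(m\), such that if \(X(L)\leq\varepsilon\leq1/C_*\) and \(\eta_L\leq\varepsilon^2\), then \(X(2L)\leq C_*\varepsilon^2\).
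\end{lemma}

\begin{proof}
Let \(\mathcal L_k\coloneqq\{2L,4L\}^k\times\{L,2L\}^{m-k}\). We show by induction on \(k\) that on \(\mathcal L_k\), we have \(x_j\leq C\varepsilon^2\) for \(j\leq k\) and \(x_j\leq C\varepsilon\) for \(j>k\), where \(C\) depends only on \(m\). The case \(k=0\) is the assumption, and the case \(k=m\) is the conclusion.

Assume the claim for \(k-1\), and let \(\bM\in\mathcal L_k\). Replacing \(M_k\) by \(L\) gives some \(\bM'\in\mathcal L_{k-1}\). Since \(M_k\geq2L\),
\begin{equation}\label{eq: square}
x_k(\bM)\leq x_k(\bM')^2\leq C\varepsilon^2.
\end{equation}
Now let \(j\neq k\). If \(M_k=2L\), then \(\bM\in\mathcal L_{k-1}\), and the bound on \(x_j(\bM)\) is already known. Otherwise \(\bM=2_k\bN\) with \(\bN\in\mathcal L_{k-1}\cap\mathcal L_k\). As \(x_j\) is non-increasing in the \(j\)th side, we may assume that \(M_j\) takes the smaller of its two allowed values, so that \(2_j\bN\in\mathcal L_k\). We have
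\[
2\pi_k(\bN)+\pi_j(\bM)=2\pi_j(\bN)+\pi_k(2_j\bN),
\]
since both sides equal \(4s_\bN-s_{2_j2_k\bN}\). Using~\eqref{eq: pi x}, and~\eqref{eq: square} for \(2_j\bN\), we get \(\pi_j(\bM)\leq4x_j(\bN)+C\varepsilon^2\). For small \(\varepsilon\), the lower bound in~\eqref{eq: pi x} then gives \(x_j(\bM)\leq C(x_j(\bN)+\varepsilon^2)\). This completes the induction.
\end{proof}

Iterating the lemma gives the criterion.

\begin{proposition}\label{prop: criterion}
There are \(\varepsilon_0,\delta>0\) and \(N_*\) such that the following hold for every \(N_0\geq N_*\).
\begin{enumerate}[label=(\alph*)]
\item If \(D_{N_0}\leq q+\delta\), then \(X(N_0)<\varepsilon_0\).
\item If \(X(N_0)<\varepsilon_0\), then \(|D_N-q|\leq C2^{-N/(2N_0)}\) for all \(N\geq N_0\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(\varepsilon_k\coloneqq2^{-2^k}/C_*\), and take \(N_*\) so large that \(\eta_{2^kN_*}\leq\varepsilon_k^2\) for all \(k\geq0\).

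By~\eqref{eq: pi x}, we have \(s_{2_i\bL}\leq2s_\bL+\eta_{N_0}\) for \(\bL\in\{N_0,2N_0\}^m\). Under the assumption of (a), it follows that \(D_\bL\leq q+C(\delta+\eta_{N_0})\) for all such \(\bL\). By~\eqref{eq: D x}, this proves (a) if \(\delta\) is small and \(N_*\) is large.

For (b), let \(L=2^kN_0\). By Lemma~\ref{lem: doubling}, \(X(L)\leq\varepsilon_k\). Hence \(|\pi_i|\leq C\varepsilon_k\) on \(\{L,2L\}^m\), and therefore
\begin{equation}\label{eq: s}
s_\bL=|\bL|L^{-m}s_L+O(\varepsilon_k),\qquad\bL\in\{L,2L\}^m.
\end{equation}
In particular, \(s_L=2^{-m}s_{2L}+O(\varepsilon_k)\). Since \(N^{-m}s_N\to0\), iterating this gives \(|s_L|\leq C\varepsilon_k\). By~\eqref{eq: s}, we then have \(s_\bL\leq C\varepsilon_k\) on \(\{L,2L\}^m\). As \(s_\bL\) is convex in each side length, it follows that \(s_N\leq C\varepsilon_k\) for all \(N\in[L,2L]\). The corresponding lower bound follows from~\eqref{eq: D x}. Finally, \(\varepsilon_k\leq2^{-N/(2N_0)}\) for such \(N\).
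\end{proof}

\section{Proof of Theorem~\ref{thm: diagram}}\label{sec: diagram}

In this section, we first verify the criterion at \(\beta=\infty\), and then prove Theorem~\ref{thm: diagram}. Let \(f_N\coloneqq N^{-m}\log Z_N\). We will use that
\begin{equation}\label{eq: derivatives}
\partial_\kappa f_N=2m\bigl(\E_N[W_e]-1\bigr),\qquad\partial_\beta f_N=m(m-1)\bigl(\E_N[W_{\partial p}]-1\bigr).
\end{equation}
Since \(\log D_N=N^m\lim_{M\to\infty}(f_N-f_M)\), the endpoints \(\theta\) and \(\theta'\) of a segment \(J\) of length \(|J|\) in the \((\beta,\kappa)\)-plane satisfy
\begin{equation}\label{eq: variation}
|\log D_N(\theta)-\log D_N(\theta')|\leq C|J|N^m\sup_J\Delta_N.
\end{equation}
The same holds for a bounded segment of the line \(\beta=\infty\).

\subsection{The model at \(\beta=\infty\)}

We begin with the subcritical case.

\begin{lemma}\label{lem: subcritical}
If \(t<t_c\), then \((t,0)\in\cF\).
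\end{lemma}

\begin{proof}
At \((0,0)\), \(Z_N=2^{N^m-1+m}\) is the number of closed 1-forms, so \(D_N=2^{m-1}\). When \(u=0\), we have \(W_{\partial p}=1\), and the two bounds on \(\E_N[W_e]\) in~\eqref{eq: sandwich} are nearest neighbor correlations of the Ising model with free and plus boundary conditions. Under the usual coupling of the free and wired random-cluster measures, their difference is at most the wired probability that an endpoint of \(e\) is connected to the boundary. By~\eqref{eq: subcritical}, we thus have \(\Delta_N\leq Ce^{-cN}\) on \([0,t]\times\{0\}\). The claim follows from~\eqref{eq: variation}.
\end{proof}

In the supercritical case, we first show that \(\sigma\) is essentially a local function of an FK--Ising configuration.

\begin{lemma}\label{lem: local}
Fix \(t\in(t_c,1)\) and \(u=0\). Let all sides of \(\bL\) be in \([N,N^3]\), and let \(k=\lfloor N/20\rfloor\). Sample \(\omega\) from \(\phi_t\) on \(\T_\bL\). Let \(g=0\) on the clusters of diameter at least \(k\), and give \(g\) an independent uniform value on each other cluster. Then the total variation distance between \(\mu_\bL\) and the law of \(dg\) tends to zero as \(N\to\infty\).
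\end{lemma}

\begin{proof}
Here \(Q=\emptyset\). If \(A\) has \(n(A)\) clusters, then \(|K(A,\emptyset)|=2^{n(A)-1}r(A)\), where \(r(A)\in[1,2^m]\) is the number of values of \(h\) on \(K(A,\emptyset)\). The law of \(A\) is therefore proportional to \(r\phi_t\). By~\eqref{eq: good}, with probability tending to one under both laws, all translates of \(B_k\) are good.

On this event, lift \(A\) periodically to \(\Z^m\). Two translates of \(B_k\) with adjacent centers share an open path of diameter at least \(k\), so their crossing clusters meet. Hence the lift has exactly one cluster of diameter at least \(k\), and this cluster is periodic. An element of \(K(A,\emptyset)\) lifts to \(d\tilde g\), where \(\tilde g\) is constant on clusters and can be taken to vanish on the large one. The difference between \(\tilde g\) and its translate by a period is constant and vanishes on the large cluster, so \(\tilde g\) is periodic. Thus \(r(A)=1\), and a uniform element of \(K(A,\emptyset)\) is obtained from \(A\) as in the statement. The claim follows.
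\end{proof}

From this, we deduce that a high power of the transfer matrix nearly has rank one.

\begin{lemma}\label{lem: supercritical}
If \(t\in(t_c,1)\), then \((t,0)\in\cH\).
\end{lemma}

\begin{proof}
Let \(N\) be even, let \(\bL\in\{N,2N\}^m\), and fix \(i\). Let \(\zeta\) and \(\zeta'\) be the restrictions of \(\sigma\) to the slices \(\{x_i=0\}\) and \(\{x_i=L_i/2\}\).

In Lemma~\ref{lem: local}, the restriction of \(g\) to a slice is determined by \(\omega\) within distance \(k+1\) of the slice, together with the values given to the clusters of diameter less than \(k\) which meet it. No such cluster meets both slices, and the two slabs involved are at distance at least \(N/3\). Given \(\omega\) in one slab, its law in the complement lies between the free and the wired measures there. By a monotone coupling, \eqref{eq: mixing} and a union bound over edges, the restrictions of \(\omega\) to the two slabs are independent up to an error \(o(1)\) in total variation. Hence the law of \((\zeta,\zeta')\) is at \(\ell^1\)-distance \(o(1)\) from a product \(\nu\otimes\nu'\) of probability vectors.

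On the other hand, this law is \(T^{L_i/2}(\zeta,\zeta')^2/Z_\bL\). Since \((\sqrt a-\sqrt b)^2\leq|a-b|\), we get
\[
\sum_{\zeta,\zeta'}\Bigl(Z_\bL^{-1/2}T^{L_i/2}(\zeta,\zeta')-\sqrt{\nu(\zeta)\nu'(\zeta')}\Bigr)^2=o(1).
\]
The matrix with entries \(\sqrt{\nu(\zeta)\nu'(\zeta')}\) has norm one, so \(\lambda_1^{L_i}/Z_\bL\to1\). With \(q=1\), this ratio is \(1/(1+x_i(\bL))\). Thus \(X(N)\to0\) along even \(N\), and Proposition~\ref{prop: criterion}(b) applies.
\end{proof}

\subsection{The phase diagram}

\begin{proof}[Proof of Theorem~\ref{thm: diagram}]
(i) Let \(\theta\in\cH\cup\cF\). If \(\theta\in\cF\), we apply Section~\ref{sec: criterion} on a compact neighborhood of \(\theta\) in \(\cR\). By Proposition~\ref{prop: criterion}(a), we have \(X(N_0)<\varepsilon_0\) at \(\theta\) for some \(N_0\geq N_*\). Since \(X(N_0)\) is continuous, this also holds near \(\theta\). Proposition~\ref{prop: criterion}(b) then gives \(|D_N-q|\leq Ce^{-cN}\) uniformly near \(\theta\). In particular, both sets are open. By~\eqref{eq: D x}, we have \(\hat\lambda_{q+1}^N\leq D_N-q+\eta_N\), which gives the gap.

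To bound \(\Delta_N\), let \(N\leq M\leq2N\), and consider the function
\[
f_N-f_M-(N^{-m}-M^{-m})\log q.
\]
It is \(O(e^{-cN})\) near \(\theta\), and its second derivatives in \(\beta\) and in \(\kappa\) are \(O(N^m)\). By Taylor's formula with step \(e^{-cN/2}\), its first derivatives are \(O(N^me^{-cN/2})\) on a smaller neighborhood. By~\eqref{eq: derivatives}, the same bound holds for \(\E_N[W_\gamma]-\E_M[W_\gamma]\) when \(\gamma\in\{e,\partial p\}\), and it extends to infinite \(\beta\) and \(\kappa\) by continuity. Summing over dyadic scales gives the bound on \(\Delta_N\).

(ii) If \(t=1\), then \(Z_N=1\), and if \(u=1\), then \(Z_N=(1+v)^{mN^m}\). In both cases \(D_N=1\). The points with \(u=0\) are covered by Lemmas~\ref{lem: subcritical} and~\ref{lem: supercritical}. For \(m=3\), the points with \(t=0\) then follow from~\eqref{eq: duality}.

It remains to consider \((0,u)\) with \(m\geq4\) and \(u<u_m\). Here \(A=\emptyset\), and the law of \(Q\) is Bernoulli percolation with parameter \(u\), weighted by the number of exact 2-forms supported in \(Q\). By the proof of Lemma~\ref{lem: domination}, the conditional probability that \(p\in Q\) is increasing in \(Q\setminus p\) and at most \(2u/(1+u)\). Fix a plaquette \(p\), let \(B\) be a box of side \(N/20\) centered at \(p\), and work on \(\T_M\) with \(M\geq N\). Let \(Q'\) have the law of \(Q\) conditioned on \(Q\subseteq B\). Every closed 2-form supported in \(B\) is exact, so the law of \(Q'\) does not depend on \(M\). Couple \(Q'\subseteq Q\) one plaquette at a time, first revealing the plaquettes outside \(B\), and then those adjacent to a revealed plaquette of \(Q\). When this exploration stops, the weights factorize, the two conditional laws agree on the remaining plaquettes, and we let \(Q'=Q\) there. The sets can thus differ at \(p\) only if \(p\) is joined to the complement of \(B\) in \(Q\). Counting paths, this has probability at most \(Cue^{-cN}\), uniformly on compact subsets of \([0,u_m)\). Since
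\[
\partial_uf_M=\binom m2\frac{\mathbb P(p\in Q)-u}{u(1-u)},
\]
we get \(|\partial_u(f_N-f_M)|\leq Ce^{-cN}\). Integrating from \((0,0)\) and letting \(M\to\infty\) gives \(D_N(0,u)\to2^{m-1}\).

(iii) Let \(\theta\in\partial\cH\), and let \(U\) be a neighborhood of \(\theta\), which we may take to be a rectangle. As \(\cH\) is open, \(U\) contains a point \(\theta_1\in\cH\) with \(\beta,\kappa<\infty\). It also contains a point \(\theta_2\notin\cH\) with \(\beta,\kappa<\infty\). Indeed, by (ii), we can take \(\theta_2=\theta\) unless \(\theta=(t_c,0)\), and in that case we take \(\theta_2\in\cR\) and use Theorem~\ref{thm: free}. By Proposition~\ref{prop: criterion} with \(q=1\), we have \(D_N(\theta_2)>1+\delta\) for all \(N\geq N_*\), while \(D_N(\theta_1)\to1\). The claim follows from~\eqref{eq: variation}.

(iv) Let \(\cH_0\) be the component of \(\cH\) which contains the connected set \(\Gamma_\cH\). By Theorem~\ref{thm: free}, the open set \(\cR\) is disjoint from \(\overline{\cH_0}\). Let \(O\) be the component of \([0,1]^2\setminus\overline{\cH_0}\) which contains \(\cR\), and let \(\Sigma\coloneqq\partial O\). Then \(\Sigma\subseteq\partial\cH_0\subseteq\partial\cH\), and \(\Sigma\) separates \(\cR\) from \(\Gamma_\cH\). Since \(\overline{\cH_0}\) is connected, so is \(O^c\). The square is unicoherent, meaning that two closed connected sets which cover it have connected intersection. Hence \(\Sigma=\overline O\cap O^c\) is connected. The sides \(u=0\) and \(t=0\) both join \(\cR\) to \(\Gamma_\cH\), and therefore meet \(\Sigma\). The first can do so only at \((t_c,0)\) and, if \(m=3\), the second only at \((0,t_c)\).
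\end{proof}

\section{Proof of Theorem~\ref{thm: lines}}\label{sec: lines}

In this section, we prove our result on Wilson lines. By Theorem~\ref{thm: diagram}(i) and~\eqref{eq: derivatives}, \(\partial_\kappa f_N\) converges locally uniformly on \(\cH\cup\cF\), so \(f\) is differentiable in \(\kappa\) there. By Lemma~\ref{lem: lebowitz}, we may therefore compute \(\langle\cdot\rangle_{\beta,\kappa}\) as the limit \(\E_\infty\) of \(\E_N\).

Until Section~\ref{sec: ratio}, we fix \(\theta_0=(t_0,u_0)\in\Gamma_\cH\), and let \((t,u)\) lie in a compact neighborhood \(U\subseteq\cH\) of \(\theta_0\).

\subsection{Comparison of tori}

Since \(|\bL|^{-1}\log D_\bL\) is non-increasing in each side, Theorem~\ref{thm: diagram}(i) gives
\begin{equation}\label{eq: anisotropic}
\log D_\bL\leq|\bL|e^{-c\min_i L_i}.
\end{equation}
The next lemma uses this to compare tori of very different shapes.

\begin{lemma}\label{lem: comparison}
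Let \(n\) be large, let all sides of \(\bL\) be in \([n,n^{20}]\), and let \(k\geq n/4\). Let \(F\) and \(F'\) be functions bounded by one, each of which depends only on the edges in a slab perpendicular to direction \(i\).
\begin{enumerate}[label=(\alph*)]
\item If the slab of \(F\) has width at most \(L_i-k\), then \(\E_\bL[F]\) differs from its limit as \(L_i\to\infty\) by at most \(Ce^{-ck}\).
\item If the two slabs are at distance at least \(k\), then \(|\E_\bL[FF']-\E_\bL[F]\,\E_\bL[F']|\leq Ce^{-ck}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Apply~\eqref{eq: D lower} and~\eqref{eq: anisotropic} with \(L_i\) replaced by \(\lceil n/4\rceil\). Since \((\sum_{j\geq2}\hat\lambda_j^k)^{1/k}\) is non-increasing in \(k\), we obtain
\begin{equation}\label{eq: trace gap}
\sum_{j\geq2}\hat\lambda_j^k\leq e^{-ck}\qquad\text{for all }k\geq n/4.
\end{equation}
Thus \(\hat T^k\) is within \(e^{-ck}\), in trace norm, of the projection onto its top unit eigenvector \(\Omega\). If the slab of \(F\) has width \(r\), then \(\E_\bL[F]=\tr(\hat F\hat T^{L_i-r})/\tr\hat T^{L_i}\). Here \(\hat F\) does not depend on \(L_i\), and its entries are bounded in absolute value by those of \(\hat T^r\), so that \(\|\hat F\|\leq1\). Hence \(\E_\bL[F]=\langle\Omega,\hat F\Omega\rangle+O(e^{-ck})\), which proves (a). For (b), we replace both powers of \(\hat T\) between the slabs by the projection.
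\end{proof}

Changing one side at a time in (a), and summing over dyadic scales, we see that \(\E_\infty\) exists on all of \(U\), and that for \(\gamma\) in a box of side \(N/2\),
\begin{equation}\label{eq: limit}
\bigl|\E_N[W_\gamma]-\E_\infty[W_\gamma]\bigr|\leq Ce^{-cN}.
\end{equation}
Let \(P\) be a straight loop in direction \(m\), and define
\[
w(k)\coloneqq\E_\infty[W_{\gamma_k}],\qquad z(k)\coloneqq\E_{(k^3,\dots,k^3,k)}[W_P].
\]
Both are continuous on \(U\), and both are at least \(t^k\) by~\eqref{eq: griffiths}.

Let \(S_N\) be the transfer matrix in direction \(m\) for a slice of side \(N\), with one Wilson line inserted, divided by \(\lambda_1\). Suppose that \(t>0\), and that \(n\) is large with \(n\geq\log(1/t)\). We claim that for \(k\in[n,4n]\) and \(N\in[n^3,n^{20}]\),
\begin{equation}\label{eq: S}
\tr S_N^k=z(k)\bigl(1+O(e^{-cn})\bigr),\qquad\langle\Omega,S_N^k\Omega\rangle=w(k)\bigl(1+O(e^{-cn})\bigr).
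\end{equation}
Indeed, \(\tr S_N^k=\E_{(N,\dots,N,k)}[W_P]\tr\hat T^k\). The last factor is \(1+O(e^{-cn})\) by~\eqref{eq: trace gap}. The first is \(z(k)+O(e^{-cn^3})\), by Lemma~\ref{lem: comparison}(a) applied in the directions \(1,\dots,m-1\). Similarly, \(\langle\Omega,S_N^k\Omega\rangle=w(k)+O(e^{-cn^3})\), by Lemma~\ref{lem: comparison}(a) in direction \(m\) and~\eqref{eq: limit}. Since \(t^k\geq e^{-4n^2}\), the claim follows. Note that the constants in~\eqref{eq: S} do not depend on \(t\).

\subsection{The pure perimeter law}

The following lemma is a finite-size criterion for the pure perimeter law.

\begin{lemma}\label{lem: line criterion}
For every \(b>0\), there are \(\delta>0\) and \(n_*\) with the following property. Suppose that \((t,u)\in U\), that \(t>0\), and that for some \(n\geq\max(n_*,\log(1/t))\),
\begin{equation}\label{eq: line criterion}
z(n)^2<(1+\delta)z(2n),\qquad w(n)>bz(n).
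\end{equation}
Then there are \(a,c'>0\) and \(\alpha\), depending on \((t,u)\), such that as \(k\to\infty\),
\begin{equation}\label{eq: asymptotics}
z(k)=e^{-\alpha k}\bigl(1+O(e^{-c'k})\bigr),\qquad w(k)=ae^{-\alpha k}\bigl(1+O(e^{-c'k})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let \(n_j\coloneqq2^jn\). For \(N=n_j^3\), let \(\Lambda_j\) be the largest eigenvalue of \(S_N\), let \(\psi_j\) be a corresponding unit eigenvector, and put
\[
a_j\coloneqq\langle\Omega,\psi_j\rangle^2,\qquad y_j\coloneqq\tr(S_N/\Lambda_j)^{n_j}-1.
\]
Since \(S_N\) is positive semidefinite, its other eigenvalues contribute at most \(y_j^{k/n_j}\), and also at most \(y_j\), to \(\tr(S_N/\Lambda_j)^k\) when \(k\geq n_j\). Hence~\eqref{eq: S} gives
\begin{equation}\label{eq: y}
z(n_j)^2/z(2n_j)\geq(1+y_j)(1-Ce^{-cn_j}).
\end{equation}
If \(y_j\leq1\), it also gives, for \(k\in[n_j,4n_j]\),
\begin{equation}\label{eq: zw}
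z(k)=\Lambda_j^k\bigl(1+O(y_j^{k/n_j}+e^{-cn_j})\bigr),\qquad w(k)=\Lambda_j^k\bigl(a_j+O(y_j+e^{-cn_j})\bigr).
\end{equation}
Let \(\varepsilon_j\coloneqq y_j+e^{-cn_j/2}\). By~\eqref{eq: line criterion} and~\eqref{eq: y}, we can make \(\varepsilon_0\) as small as we wish by the choice of \(\delta\) and \(n_*\). If \(\varepsilon_j\) is small, then~\eqref{eq: zw} gives \(z(2n_j)^2/z(4n_j)=1+O(\varepsilon_j^2)\), and~\eqref{eq: y} for \(j+1\) gives \(\varepsilon_{j+1}\leq C\varepsilon_j^2\). Therefore \(C\varepsilon_j\leq(C\varepsilon_0)^{2^j}\) for all \(j\).

Comparing~\eqref{eq: zw} for \(j\) and for \(j+1\) at \(k=n_{j+1}\), we find that
\[
n_{j+1}|\log\Lambda_{j+1}-\log\Lambda_j|\leq C\varepsilon_j,\qquad|a_{j+1}-a_j|\leq C\varepsilon_j.
\]
Hence there are \(\alpha\) and \(a\) such that \(n_j|\log\Lambda_j+\alpha|\leq C\varepsilon_j\) and \(|a_j-a|\leq C\varepsilon_j\). By~\eqref{eq: line criterion} and~\eqref{eq: zw}, we have \(a\geq b-C\varepsilon_0>0\). Since \(\varepsilon_j\) is exponentially small in \(n_j\), \eqref{eq: asymptotics} follows from~\eqref{eq: zw}.
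\end{proof}

Next, we verify this criterion near \(\theta_0\).

\begin{lemma}\label{lem: verify}
The point \(\theta_0\) has a neighborhood in which~\eqref{eq: asymptotics} holds whenever \(t>0\).
\end{lemma}

\begin{proof}
Assume first that \(t_0>0\). We claim that at \(\theta_0\), we have \(z(n)^2/z(2n)\to1\) and \(\liminf_n w(n)/z(n)>0\). If \(t_0=1\) or \(u_0=1\), this holds since \(z(n)=w(n)=t_0^n\). Otherwise \(u_0=0\) and \(t_0\in(t_c,1)\). Then \(z(n)\to1\) by Lemma~\ref{lem: local}. By~\eqref{eq: sandwich}, \(w(n)\) is at least the free Ising two-point function, which is bounded away from zero. This proves the claim. We can thus choose \(b\), and then \(n>\max(n_*,\log(1/t_0))\), such that~\eqref{eq: line criterion} holds at \(\theta_0\). By continuity, Lemma~\ref{lem: line criterion} applies in a neighborhood of \(\theta_0\).

Now assume that \(t_0=0\). Then \(u_0>0\), so we may assume that \(\beta\) is bounded. Let \(n\coloneqq\lceil\log(1/t)\rceil\). We show that, uniformly in \(\beta\),
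\begin{equation}\label{eq: small t}
z(n)\leq t^n\bigl(1+o(1)\bigr)\qquad\text{as }t\to0.
\end{equation}
Since \(z(2n)\geq t^{2n}\) and \(w(n)\geq t^n\), this gives~\eqref{eq: line criterion} with \(b=1/2\) for all small \(t\).

Let \(\E'\) be the expectation at \((0,u)\) on the torus in the definition of \(z(n)\). Expanding \(\prod_e(1+tW_e)\), and using that all terms in the denominator are non-negative, we get
\[
z(n)=\frac{\sum_\gamma t^{|\gamma|}\E'[W_{P+\gamma}]}{\sum_\gamma t^{|\gamma|}\E'[W_\gamma]}\leq\sum_\gamma t^{|\gamma|}\E'[W_{P+\gamma}],
\]
where \(\gamma\) ranges over all sets of edges. Call the edges in direction \(m\) vertical. The expectation \(\E'\) is invariant under addition of closed 1-forms. Hence a term vanishes unless \(\gamma\) has even degree at every vertex and an odd number of edges in each of the \(n\) layers of vertical edges.

Such a set is determined by its non-vertical edges together with its vertical edges in the first layer. If \(|\gamma|=n+j\), there are at most \(j+1\) of these edges, so there are at most \(n^{3m(j+1)}\) choices of \(\gamma\). Since \(t\leq e^{1-n}\), the terms with \(j\geq1\) sum to \(o(t^n)\).

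If \(j=0\), then \(\gamma\) is a translate \(P'\) of \(P\). The term \(P'=P\) equals \(t^n\). No two edges of \(P\) lie in a common plaquette, so their spins are independent given all other spins. Each of them has conditional mean at most \(\tanh(4(m-1)\beta)\) in absolute value. For \(P'\neq P\), this gives \(\E'[W_PW_{P'}]\leq\tanh(4(m-1)\beta)^n\). There are at most \(n^{3m}\) translates, and~\eqref{eq: small t} follows.
\end{proof}

\subsection{The Marcu--Fredenhagen ratio}\label{sec: ratio}

Let \(\ell(R,R')\) be the expectation under \(\E_\infty\) of the Wilson loop around an \(R\times R'\) rectangle. Our last lemma bounds closed loops in terms of the decay rate of open lines. Here, the constants may depend on \((t,u)\).

\begin{lemma}\label{lem: loops}
If \((t,u)\in\cH\), \(t>0\), and~\eqref{eq: asymptotics} holds, then \(\ell(R,R)\leq Ce^{-4\alpha R}\) for all \(R\).
\end{lemma}

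\begin{proof}
Let \(R\) be large, and let \(n\coloneqq\lfloor R^{1/3}\rfloor\) and \(N\coloneqq R^3\). Define \(\tilde S\) in the same way as \(S_N\), but with two Wilson lines, at distance \(R\) along the first axis. Let \(P\) and \(P'\) be the corresponding loops in the torus with sides \((N,\dots,N,n)\). By Lemma~\ref{lem: comparison}(b), the covariance of \(W_P\) and \(W_{P'}\) is \(O(e^{-cn^3})\). Since \(\tilde S\) is positive semidefinite, \eqref{eq: trace gap}, \eqref{eq: S} and~\eqref{eq: asymptotics} give
\[
\|\tilde S\|^n\leq\tr\tilde S^n=z(n)^2\bigl(1+O(e^{-cn})\bigr)=e^{-2\alpha n}\bigl(1+O(e^{-cn})\bigr).
\]
Let \(\Phi\) be \(\Omega\) multiplied by the Wilson line along the segment in the slice which joins the two lines. By Lemma~\ref{lem: comparison}(a) and~\eqref{eq: limit}, for \(R'\leq R+1\) we have
\[
\ell(R,R')=\langle\Phi,\tilde S^{R'}\Phi\rangle+O(e^{-cR^3}).
\]
As \(\ell(R,R')\geq t^{4R+2}\), it follows that for \(R'\leq R\),
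\[
\ell(R,R'+1)\leq e^{-2\alpha}\bigl(1+Ce^{-cR^{1/3}}\bigr)\ell(R,R').
\]
We apply this to the pairs \((R,R)\) and \((R+1,R)\), and use that \(\ell\) is symmetric. This gives
\[
\ell(R+1,R+1)\leq e^{-4\alpha}\bigl(1+Ce^{-cR^{1/3}}\bigr)\ell(R,R).
\]
The errors are summable in \(R\), and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: lines}]
(i) Let \(\cH'\) be the union, over \(\theta_0\in\Gamma_\cH\), of open neighborhoods as in Lemma~\ref{lem: verify}. The pure perimeter law is then~\eqref{eq: asymptotics}. Conditioning on the spins outside \(\gamma_n\), as in the proof of that lemma, gives \(w(n)\leq\tanh(4(m-1)\beta+2\kappa)^n\), so \(\alpha>0\). The paths \(\gamma_n'\) and \(\gamma_n''\) each consist of segments of lengths \(n\), \(2n\) and \(n\). By~\eqref{eq: griffiths}, \eqref{eq: asymptotics} and Lemma~\ref{lem: loops},
\[
\liminf_{n\to\infty}\MF_n\geq\liminf_{n\to\infty}\frac{w(n)^4w(2n)^2}{\ell(2n,2n)}\geq\frac{a^6}C>0.
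\]

(ii) Let \((t,u)\in\cF\). If the endpoints of \(\gamma_n'\) lie in different clusters of \(A\), and \(g\) is the indicator of one of these, then \(dg\in K(A,Q)\) and \(dg(\gamma_n')=1\). By Lemma~\ref{lem: domination}, we therefore have
\[
\E_\infty[W_{\gamma_n'}]\leq Ce^{-2c_1(t)n}.
\]
Here \(c_1(t)>0\) can be taken to be non-increasing, and path counting shows that we can let \(c_1(t)\to\infty\) as \(t\to0\).

Next, let \(\gamma=\gamma_n'+\gamma_n''\), and work on \(\T_N\). For a plaquette \(p\), let \(r_p\coloneqq\min(\dist(p,\gamma)-2,N/10)\). Let \(\mathcal G_p\) be the decreasing event that either \(p\notin Q\), or the component of \(p\) lies in a box of side \(r_p\). If all these events occur, then every vortex \(\nu\) of every \(\sigma\in K(A,Q)\) is small, and \(\tau_\nu\) vanishes on \(\gamma\). Since \(\sigma+\sum_\nu\tau_\nu\) is closed and \(\gamma\) is contractible, we then have \(\sigma(\gamma)=0\). By Lemma~\ref{lem: domination} and the FKG inequality for the dominating measure,
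\[
\E_N[W_\gamma]\geq\prod_p\Bigl(1-\min\Bigl(\frac{2u}{1+u},Ce^{-cr_p}\Bigr)\Bigr).
\]
Letting \(N\to\infty\), we get \(\E_\infty[W_\gamma]\geq e^{-8c_2(u)n}\), where \(c_2\) is locally bounded on \([0,u_m)\). By dominated convergence, \(c_2(u)\to0\) as \(u\to0\).

Hence \(\MF_n\to0\) whenever \(c_1(t)>2c_2(u)\). This holds in a neighborhood of each point of \(\Gamma_\cF\), which completes the proof.
\end{proof}

\end{document}
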